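\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{coroll}[theorem]{Corollary}
\newtheorem{thlett}{Theorem}
\renewcommand{\thethlett}{\Alph{thlett}}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HS}{\mathcal{S}(3)}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\LMO}{Z^{\mathrm{LMO}}}

\title{The Casson invariant and the $J_k$-equivalence\\ among homology 3-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

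\begin{document}
\maketitle

\begin{quote}
\textsc{Abstract.} We prove that, in any genus $g\geq 2$, the Casson invariant maps every term $J_k$ of the Johnson filtration onto $\Z$. This was known for $k\leq 4$. The proof compares Morita's cocycle for the core of the Casson invariant with Deligne's non-residually finite extension of the symplectic group. We then show that, for all $n\geq 2$, the degree $n$ part of the logarithm of the LMO invariant is preserved by $J_{2n+1}$-equivalence. These invariants classify homology 3-spheres under $J_k$-equivalence up to a finite group for every $k$, and they classify them completely for $k\leq 14$.
\end{quote}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A 3-manifold can be modified by cutting it along a surface and regluing it with a mapping class. In this way, any filtration of the mapping class group produces a sequence of finer and finer equivalence relations among 3-manifolds. Two filtrations are of special interest. Let $\Sigma=\Sigma_{g,1}$ be a compact connected oriented surface of genus $g$ with one boundary component, and let $\M$ be its mapping class group. Write $\pi:=\pi_1(\Sigma)$ and $H:=H_1(\Sigma;\Z)$, and let $\omega$ be the intersection form. The \emph{Torelli group} $\I$ is the kernel of $\M\to\Sp(H)$. The first filtration is its lower central series $(\Gamma_k\I)_{k\geq1}$. The second one is the \emph{Johnson filtration}
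\[ J_k:=\operatorname{Ker}\big(\M\longrightarrow \operatorname{Aut}(\pi/\Gamma_{k+1}\pi)\big),\qquad k\geq 1. \]
We have $\Gamma_k\I\subset J_k$ and $J_1=\I$, and we also write $\K:=J_2$.

Let $\HS$ be the monoid of oriented homology 3-spheres under connected sum. For a surface $\Sigma\subset M$ and $\varphi\in\M$, we denote by $M_\varphi$ the manifold obtained by cutting $M$ along $\Sigma$ and regluing with $\varphi$. We say that $M_\varphi$ is \emph{$Y_k$-equivalent} to $M$ if $\varphi\in\Gamma_k\I$, and \emph{$J_k$-equivalent} to $M$ if $\varphi\in J_k$. When $\Sigma$ is allowed to vary, these are equivalence relations on $\HS$ \cite{MM}. The $Y_k$-equivalence is governed by finite-type invariants \cite{Gou,Hab}, and much less is known about the $J_k$-equivalence. Morita \cite{Mor89}, Pitsch \cite{Pit} and Faes \cite{Fae} proved that it is trivial on $\HS$ for $k=2$, $3$ and $4$ respectively. Pitsch and Riba \cite{PR} then showed that it is not trivial for $k=5$: the invariant $\lambda_2-18\lambda^2+3\lambda$ vanishes on the homology spheres built from $J_5$, but not on the Poincar\'e sphere. Here $\lambda$ is the Casson invariant and $\lambda_2$ is the second Ohtsuki invariant. The purpose of this paper is to treat all values of $k$.

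The Casson invariant plays a special role in this question. Call $\Sigma\subset S^3$ a \emph{Heegaard embedding} if $\Sigma$ is a Heegaard surface with a disk removed. Morita \cite{Mor89,Mor91} showed that, on $J_3$, the map $\varphi\mapsto\lambda(S^3_\varphi)$ is a homomorphism which does not depend on the Heegaard embedding. We still denote it by $\lambda$. It is given by
\begin{equation}\label{eqcore}
\lambda=-\tfrac1{24}\,d: J_3\longrightarrow \Z,
\end{equation}
where $d:\K\to\Z$ is the \emph{core of the Casson invariant}, the homomorphism taking the value $4h(h-1)$ on the twist along a bounding curve of genus $h$. Hain \cite{Hai97} proved that $\lambda(J_k)\neq 0$ for all $k$. The equality $\lambda(J_3)=\Z$ is due to Morita and to Massuyeau and Meilhan \cite{MM}. Faes \cite{Fae} obtained $\lambda(J_4)=\Z$ by constructing an explicit element, and left open the possibility that surjectivity fails for some $k\geq5$. We show that it never does.

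\begin{thlett}\label{thA}
For all $g\geq 2$ and all $k\geq 3$, the homomorphism $\lambda:J_k\to\Z$ is surjective.
\end{thlett}

The range is optimal, as $J_3$ is trivial in genus $1$. To state our other results, let $\A_n$ be the abelian group generated by connected vertex-oriented trivalent graphs with $2n$ vertices, modulo the AS and IHX relations. The logarithm of the LMO invariant \cite{LMO} of $M\in\HS$ is a series
\[ \log \LMO(M)=\sum_{n\geq1}z_n(M),\qquad z_n(M)\in\A_n\otimes\Q . \]
Its first term is $z_1=\pm\frac12\lambda\,\theta$, where $\theta$ is the theta graph and the sign depends on conventions. By Theorem \ref{thA}, no $J_k$-equivalence retains any information on $z_1$. All the other terms behave in the opposite way.

\begin{thlett}\label{thB}
For all $n\geq2$, the invariant $z_n$ is preserved by $J_{2n+1}$-equivalence.
\end{thlett}

The index $2n+1$ is optimal, because $z_n$ is not preserved by $Y_{2n}$-equivalence. The invariant of Pitsch and Riba corresponds to $n=2$. Together, Theorems \ref{thA} and \ref{thB} lead to the following classification.

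\begin{thlett}\label{thC}
Let $k\geq3$. The quotient $\HS/J_k$ is a finitely generated abelian group of rank $\sum_{2\leq n<k/2}\operatorname{rk}\A_n$. Moreover, the following holds for all $M,M'\in\HS$.
\begin{enumerate}
\item We have $z_n(M)=z_n(M')$ for all $2\leq n<k/2$ if and only if $M^{\#N}$ and $M'^{\#N}$ are $J_k$-equivalent for some $N\geq1$.
\item If $k\leq14$, or more generally if $\HS/Y_k$ is torsion-free, then one can take $N=1$. In this case, $M$ and $M'$ are $Y_k$-equivalent if and only if they are $J_k$-equivalent and $\lambda(M)=\lambda(M')$.
\end{enumerate}
\end{thlett}

For instance, the $J_5$-equivalence and the $J_6$-equivalence coincide, and they are classified by $\lambda_2-18\lambda^2+3\lambda$. For $k\geq15$ our classification is complete only up to a finite group. This group is a quotient of the torsion subgroup of $\HS/Y_k$, and we do not know whether it is always trivial.

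The proof of Theorem \ref{thA} is not constructive. It rests on Deligne's theorem \cite{Del} about the universal cover of the symplectic group. Nowak \cite{Now} recently used this theorem to show that quotients of mapping class groups by terms of the lower central series of the Torelli group are not residually finite. Our argument is in the same spirit, and its point is to keep track of the exact integer constants. Theorems \ref{thB} and \ref{thC} also use the stable injectivity of the rational Johnson homomorphisms. This is established in the preprint \cite{NW} of Naef and Willwacher, following \cite{FNW,KRW}. For $n\leq3$ and $k\leq8$, the earlier work of Morita, Sakasai and Suzuki \cite{MSS} is enough. The idea of applying such an injectivity result to finite-type invariants comes from \cite{MSS,PR}. It gives the invariance of $z_n$ only up to an unknown multiple of $\lambda$, and we show that this multiple is zero by a $2$-adic approximation argument.

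We prove Theorem \ref{thA} in Section \ref{sec2}, Theorem \ref{thB} in Section \ref{sec3} and Theorem \ref{thC} in Section \ref{sec4}. Appendix \ref{appA} contains the computation of $\A_n$ over the integers for $n\leq6$, which is responsible for the bound $14$.

\section{Special elements of $J_k$}\label{sec2}

In this section, we show that if $\lambda(J_k)$ were a proper subgroup of $\Z$, then Morita's map $d$ would define a finite quotient which is forbidden by Deligne's theorem.

\subsection{The theorems of Morita and Deligne}

Let $\sigma:\Sp(H)\times\Sp(H)\to\Z$ be Meyer's signature cocycle \cite{Mey}, which we also regard as a cocycle on $\M$. It vanishes when one of its arguments is the identity of $H$, and it is compatible with stabilization of the genus. Morita defines $d$ on the whole mapping class group, as follows (see \cite{Mor89,Mor91}, and \cite{MM} for a review).

\begin{theorem}[Morita]\label{thMor}
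Let $g\geq3$. There are a crossed homomorphism $\kappa:\M\to H$ vanishing on $\K$, and an extension $d:\M\to\Z$ of the core of the Casson invariant, such that for all $f,h\in\M$
\begin{equation}\label{eqd}
d(f)+d(h)-d(fh)=\omega\big(\kappa(f^{-1}),\kappa(h)\big)+3\,\sigma(f,h).
\end{equation}
\end{theorem}

The signs of the two terms on the right depend on conventions and will play no role. In genus $2$, we restrict $d$ and $\kappa$ along the inclusion $\Sigma_{2,1}\subset\Sigma_{3,1}$. Then \eqref{eqd} holds for all $g\geq2$, with $\kappa$ taking values in a free abelian group $H'\supset H$ of finite rank on which $\I$ acts trivially. In particular $\kappa$ is a homomorphism on $\I$. As $\omega$ is alternating, \eqref{eqd} gives
\begin{equation}\label{eqpower}
d(\psi^N\varphi)=N\,d(\psi)+d(\varphi)\qquad\text{for all }\psi\in\I,\ \varphi\in\K,\ N\geq1.
\end{equation}

Let $\widetilde{\Sp}(H)$ be the preimage of $\Sp(H)$ in the universal cover of $\Sp(H\otimes\mathbb R)$. It is a central extension
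\[ 1\longrightarrow\langle c\rangle\simeq\Z\longrightarrow\widetilde{\Sp}(H)\longrightarrow\Sp(H)\longrightarrow1, \]
and we write $x\mapsto\bar x$ for the projection. The class of $\sigma$ is $\pm4$ times the class of this extension \cite{Mey,Tur}. Equivalently, there is a map $\Phi:\widetilde{\Sp}(H)\to\Z$ such that
\begin{equation}\label{eqPhi}
\Phi(x)+\Phi(y)-\Phi(xy)=\sigma(\bar x,\bar y)\qquad\text{and}\qquad\Phi(c)=\pm4.
\end{equation}

\begin{theorem}[Deligne \cite{Del}]\label{thDel}
For $g\geq2$, every finite-index subgroup of $\widetilde{\Sp}(H)$ contains $c^2$.
\end{theorem}

\subsection{Congruence subgroups}

The next lemma is a form of the congruence subgroup property of unipotent groups. It will be used again in Section \ref{sec3}.

\begin{lemma}\label{lemcong}
For all $k,N\geq1$, there is a finite-index normal subgroup $\M(k,N)$ of $\M$ such that every element of $\M(k,N)\cap\I$ can be written $\psi^N\varphi$ with $\psi\in\I$ and $\varphi\in J_k$.
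\end{lemma}

\begin{proof}
Let $I$ be the augmentation ideal of $\Z\pi$. The group $\Z\pi/I^{k+1}$ is free abelian of finite rank $r$, so the action of $\M$ on it is a representation $\rho:\M\to\operatorname{GL}_r(\Z)$. By Magnus' theorem $\pi\cap(1+I^{k+1})=\Gamma_{k+1}\pi$, hence $\operatorname{Ker}\rho\subset J_k$. The Torelli group acts trivially on each quotient $I^j/I^{j+1}\simeq H^{\otimes j}$. So, in a suitable basis, $U:=\rho(\I)$ is a group of unitriangular integer matrices.

Let $\mathfrak u$ be the $\Q$-span of $\log U$. By Malcev's theory, $\log U$ contains a lattice of $\mathfrak u$ (see \cite[Chapter 6]{Seg}). Hence there is an integer $e\geq1$ such that $e\cdot(\mathfrak u\cap\operatorname{Mat}_r(\Z))\subset\log U$. Set $m:=r!\,eN$, and let $\M(k,N)$ be the kernel of the reduction of $\rho$ modulo $m$. If $h\in\M(k,N)\cap\I$, the matrix
\[ \log\rho(h)=\sum_{i=1}^{r-1}\frac{(-1)^{i+1}}{i}\,(\rho(h)-1)^i \]
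lies in $eN\cdot(\mathfrak u\cap\operatorname{Mat}_r(\Z))$. It is therefore equal to $N\log\rho(\psi)$ for some $\psi\in\I$. Then $\psi^{-N}h\in\operatorname{Ker}\rho\subset J_k$.
\end{proof}

\subsection{The image of $J_k$ under the Casson invariant}

\begin{proof}[Proof of Theorem \ref{thA}]
Suppose that $\lambda(J_k)\neq\Z$. Then $\lambda(J_k)\subset p\Z$ for some prime $p$. We set $N:=24p$, so that $d(J_k)\subset N\Z$ by \eqref{eqcore}. Consider
\[ \M':=\{f\in\M(k,N)\ \mid\ \kappa(f)\in NH'\}. \]
The crossed homomorphism $\kappa$ defines an affine action of $\M(k,N)$ on the finite set $H'/NH'$, and $\M'$ is the stabilizer of $0$. So $\M'$ is a finite-index subgroup of $\M$, and its image $G$ has finite index in $\Sp(H)$. By \eqref{eqd},
\begin{equation}\label{eqmodN}
d(f)+d(h)-d(fh)\equiv3\,\sigma(f,h)\pmod N\qquad\text{for all }f,h\in\M'.
\end{equation}
If $h\in\M'\cap\I$, then Lemma \ref{lemcong} and \eqref{eqpower} give $d(h)\equiv0\pmod N$. As $\sigma(f,h)=0$ for such an $h$, we get $d(fh)\equiv d(f)$ for all $f\in\M'$. Thus $d$ induces a map $\bar d:G\to\Z/N\Z$, which satisfies \eqref{eqmodN} and $\bar d(1)=0$.

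Let $\widetilde G$ be the preimage of $G$ in $\widetilde{\Sp}(H)$. Comparing \eqref{eqPhi} and \eqref{eqmodN}, we see that
\[ \chi:\widetilde G\longrightarrow\Z/N\Z,\qquad x\longmapsto3\,\Phi(x)-\bar d(\bar x) \]
is a homomorphism, and that $\chi(c)=\pm12$. Hence $\chi(c^2)=\pm24$, which is not zero in $\Z/24p\Z$. The kernel of $\chi$ is then a finite-index subgroup of $\widetilde{\Sp}(H)$ which does not contain $c^2$. This contradicts Theorem \ref{thDel}.
\end{proof}

\begin{rem}
The argument has no slack. The integer $24$ of \eqref{eqcore} is exactly the product of the factor $3$ in \eqref{eqd}, the factor $4$ in \eqref{eqPhi} and the exponent $2$ in Deligne's theorem.
\end{rem}

The reduction of $\varphi\mapsto\lambda(S^3_\varphi)$ modulo $2$ is a homomorphism on the whole Torelli group, namely a Birman--Craggs homomorphism \cite{BC}. We thus get the following.

\begin{coroll}
For $g\geq2$, no term of the Johnson filtration is contained in $[\I,\I]$.
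\end{coroll}

\section{Invariants of the $J_k$-equivalence}\label{sec3}

This section is devoted to Theorem \ref{thB}. We first show that $z_n-\xi_n\lambda$ is preserved by $J_{2n+1}$-equivalence for some $\xi_n\in\A_n\otimes\Q$. We then prove that $\xi_n=0$ by evaluating this invariant on a suitable sequence of homology spheres.

\subsection{The $Y$-filtration and the LMO invariant}

An invariant $F$ of homology 3-spheres with values in a $\Q$-vector space has \emph{degree $<k$} if, for any surface $\Sigma\subset M$, the linear extension of $\psi\mapsto F(M_\psi)$ to $\Q\I$ vanishes on the $k$-th power of the augmentation ideal. This is the notion of finite-type invariant of Goussarov and Habiro. We denote by $Y_k\HS$ the set of homology spheres which are $Y_k$-equivalent to $S^3$. We need the following results of \cite{Gou,Hab,GGP,Le}, which are surveyed in \cite{HM}.

\begin{theorem}[Goussarov, Habiro, Le]\label{thGHL}
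\leavevmode
\begin{enumerate}
\item For each $k$, the monoid $\HS/Y_k$ is a finitely generated abelian group. The Casson invariant induces an isomorphism $\HS/Y_3\simeq\Z$.
\item For $n\geq2$, we have $Y_{2n-1}\HS/Y_{2n}=0$, and clasper surgery defines a surjective homomorphism $\A_n\to Y_{2n}\HS/Y_{2n+1}$.
\item The invariant $z_n$ is additive and has degree $<2n+1$. For $n\geq2$, its composition with the surgery map is, up to sign, the canonical map $\A_n\to\A_n\otimes\Q$.
\end{enumerate}
\end{theorem}

If $F$ has degree $<k$, the binomial formula shows that for $\psi,\varphi\in\I$ and $N\geq0$,
\begin{equation}\label{eqbinom}
F(M_{\psi\varphi^N})=\sum_{i=0}^{k-1}\binom Ni\,F\big(M_{\psi(\varphi-1)^i}\big),
\end{equation}
where $F(M_{\bullet})$ is extended linearly to the group ring.

\begin{lemma}\label{lemroot}
Let $F$ have degree $<k$, and let $\varphi\in\I$ have a positive power in $\Gamma_k\I$. Then $F(M_{\psi\varphi})=F(M_\psi)$ for all $\psi\in\I$.
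\end{lemma}

\begin{proof}
If $\varphi^N\in\Gamma_k\I$, then $\varphi^N-1$ lies in the $k$-th power of the augmentation ideal. So the polynomial \eqref{eqbinom} takes the value $F(M_\psi)$ for infinitely many $N$, and it is constant.
\end{proof}

\subsection{Comparison of the two filtrations}

Let $\tau_w:J_w\to\operatorname{Hom}(H,\Gamma_{w+1}\pi/\Gamma_{w+2}\pi)$ be the $w$-th Johnson homomorphism, whose kernel is $J_{w+1}$. It induces a linear map on $\mathfrak t_w:=(\Gamma_w\I/\Gamma_{w+1}\I)\otimes\Q$. Hain \cite{Hai97} showed that $\bigoplus_w\mathfrak t_w$ is a central extension, by a line of degree $2$, of the graded Lie algebra associated with the relative completion of $\M$. The Johnson homomorphisms factor through the latter. By \cite[Theorem 1]{NW}, the resulting map is injective in degree $w$ as soon as $g\geq3w$. We record this as follows. In degree $1$, it goes back to Johnson \cite{Joh}.

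\begin{theorem}[Hain; Naef, Willwacher]\label{thNW}
Let $g\geq\max(3w,6)$. The kernel of the map induced by $\tau_w$ on $\mathfrak t_w$ is trivial if $w\neq2$, and is a line if $w=2$.
\end{theorem}

\begin{coroll}\label{corroot}
Let $k\geq3$ and $g\geq3k$. Any $\varphi\in J_k$ with $\lambda(\varphi)=0$ has a positive power in $\Gamma_k\I$.
\end{coroll}

\begin{proof}
The homomorphism $d:\K\to\Z$ is invariant under conjugation. So it vanishes on $\Gamma_3\I\subset[\K,\I]$ and defines a linear form on $\mathfrak t_2$. An element of $J_3$ with $d\neq0$ has a positive power in $\Gamma_2\I$, by the case $w=1$ of Theorem \ref{thNW}. Therefore $d$ is injective on the kernel of $\tau_2$ in $\mathfrak t_2$.

Suppose now that $\varphi^a\in\Gamma_w\I$ with $a\geq1$ and $w<k$. We have $\tau_w(\varphi^a)=0$ and $d(\varphi^a)=0$, so the class of $\varphi^a$ in $\mathfrak t_w$ is zero. This means that a positive power of $\varphi^a$ lies in $\Gamma_{w+1}\I$. We conclude by induction on $w$.
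\end{proof}

For each $k\geq3$, we use Theorem \ref{thA} to choose $\varphi_0\in J_k(\Sigma_{2,1})$ with $\lambda(\varphi_0)=1$. We set $P_k:=S^3_{\varphi_0}$ for a Heegaard embedding of $\Sigma_{2,1}$. Thus $P_k$ is $J_k$-equivalent to $S^3$, and $\lambda(P_k)=1$.

\begin{propo}\label{propxi}
Let $k\geq3$, and let $F$ be an additive invariant of degree $<k$. Then $F-F(P_k)\lambda$ is preserved by $J_k$-equivalence.
\end{propo}

\begin{proof}
Let $\Sigma\subset M$ and $\varphi\in J_k(\Sigma)$. Set $a:=-d(\varphi)/24\in\Z$, and write $a=s-r$ with $r,s\geq0$. We enlarge $\Sigma$ by taking its boundary connected sum with $\max(r,s,2k)$ copies of the above Heegaard embedding of $\Sigma_{2,1}$, placed in disjoint small balls of $M$. Let $\varphi_i$ be the copy of $\varphi_0$ supported on the $i$-th one. The elements $\psi:=\varphi\varphi_1\cdots\varphi_r$ and $\psi':=\varphi_1\cdots\varphi_s$ belong to $J_k$ and have the same value of $d$. By Corollary \ref{corroot} and Lemma \ref{lemroot}, we have $F(M_\psi)=F(M_{\psi'})$. Since $M_\psi=M_\varphi\#P_k^{\#r}$ and $M_{\psi'}=M\#P_k^{\#s}$, we obtain
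\[ F(M_\varphi)-F(M)=a\,F(P_k). \]
The same formula applies to the invariant $\lambda$, and gives $a=\lambda(M_\varphi)-\lambda(M)$.
\end{proof}

\subsection{A continuity property}

We now consider gluing maps which do not necessarily belong to the Torelli group.

\begin{propo}\label{propcont}
Let $F:\HS\to\Z$ be an invariant of degree $<k$ which vanishes on $S^3$ and is preserved by $J_k$-equivalence. Let $\Sigma\subset S^3$ be a Heegaard embedding of genus $g\geq3$, and let $N\geq1$. Then $\M$ has a finite-index normal subgroup $\M'$ with the following property: if $u\in\M'$ and $S^3_u$ is a homology sphere, then $F(S^3_u)\in N\Z$.
\end{propo}

\begin{proof}
Set $N':=k!\,N$ and $\M'':=\M(k,N')$. Any $t\in\M''\cap\I$ is of the form $\psi^{N'}\varphi$ with $\psi\in\I$ and $\varphi\in J_k$, so that $F(S^3_t)=F(S^3_{\psi^{N'}})$. As $N$ divides $\binom{N'}i$ for $1\leq i<k$, formula \eqref{eqbinom} gives
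\begin{equation}\label{eqtor}
F(S^3_t)\in N\Z\qquad\text{for all }t\in\M''\cap\I .
\end{equation}

Let $\mathcal H_A,\mathcal H_B\subset\M$ be the subgroups of mapping classes that extend to the two handlebodies, named so that $S^3_{aub}\cong S^3_u$ for $a\in\mathcal H_A$ and $b\in\mathcal H_B$. Let $A,B\subset H$ be the corresponding Lagrangians. We have $H=A\oplus B$ and $H_1(S^3_u)\simeq H/(A+u_*B)$. The image of $\mathcal H_A$ in $\Sp(H)$ is the whole stabilizer of $A$ \cite{Bir}, which is isomorphic to $\operatorname{Sym}_g(\Z)\rtimes\operatorname{GL}_g(\Z)$. Here $\operatorname{Sym}_g(\Z)$ is the additive group of symmetric matrices. The image of $\mathcal H_A\cap\M''$ has finite index in this stabilizer. By the congruence subgroup property of $\operatorname{SL}_g(\Z)$ for $g\geq3$ \cite{BLS}, there is an $m\geq1$ such that this image contains all the elements of the stabilizer which are congruent to the identity modulo $m$. We choose $m$ so that the same holds for $B$, and we let $\M'$ be the subgroup of $\M''$ acting trivially on $H/mH$.

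Let $u\in\M'$ be such that $S^3_u$ is a homology sphere. Write $u_*=(u_{ij})$ in blocks, with respect to dual bases of $A$ and $B$. The block $u_{22}$ is a presentation matrix of $H_1(S^3_u)$, so it is invertible over $\Z$, and
\[ u_*=\begin{pmatrix}u_{11}-u_{12}u_{22}^{-1}u_{21}&u_{12}\\0&u_{22}\end{pmatrix}
\begin{pmatrix}1&0\\u_{22}^{-1}u_{21}&1\end{pmatrix}. \]
The matrix $u_{22}^{-1}u_{21}$ is symmetric, so both factors are symplectic. They are congruent to the identity modulo $m$, and they stabilize $A$ and $B$ respectively. Hence they lift to $a\in\mathcal H_A\cap\M''$ and $b\in\mathcal H_B\cap\M''$. Then $t:=a^{-1}ub^{-1}$ belongs to $\M''\cap\I$ and $S^3_u\cong S^3_t$. We conclude by \eqref{eqtor}.
\end{proof}

\subsection{A sequence of homology spheres}

We recall the description of the LMO invariant by the \AA rhus integral \cite{BGRT}, with the conventions of \cite{BL}. Let $L\subset S^3$ be a framed link with invertible linking matrix $x=(x_{ij})$, and write $x^{-1}=(x^{ij})$. In terms of uni-trivalent diagrams, the normalized Kontsevich integral $\check Z(L)$ has the form $\exp(\frac12\sum x_{ij}s_{ij})\sqcup R$. Here $s_{ij}$ is the strut with ends colored by $i$ and $j$, and no diagram of $R$ contains a strut. One sets
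\begin{equation}\label{eqaarhus}
Z_0(L):=\Big\langle\exp\Big(-\frac12\sum x^{ij}s_{ij}\Big),\,R\Big\rangle,
\end{equation}
where the pairing is the sum of all the ways of gluing the legs according to their colors. Let $Z_\pm$ be the value of $Z_0$ on the $\pm1$-framed unknot, and let $\varsigma_\pm$ be the numbers of positive and negative eigenvalues of $x$. If surgery along $L$ gives a homology sphere $M$, then
\begin{equation}\label{eqLMO}
\LMO(M)=Z_+^{-\varsigma_+}Z_-^{-\varsigma_-}Z_0(L).
\end{equation}
Bar-Natan and Lawrence \cite{BL} computed $Z_\pm=\langle\Omega,\Omega\rangle^{-1}\exp(\mp\theta/16)$, where $\Omega$ is the wheels element. We only need the consequence
\begin{equation}\label{eqanomaly}
Z_-/Z_+=\exp(\theta/8).
\end{equation}

The idea of the next proposition is that $Z_0(L)$ depends continuously on $x$ in the $2$-adic topology, whereas the signature of $x$ does not.

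\begin{propo}\label{propseq}
There are a Heegaard embedding $\Sigma\subset S^3$ of genus $4$ and a sequence $(u_m)_{m\geq1}$ in $\M$ with the following properties.
\begin{enumerate}
\item Each finite-index normal subgroup of $\M$ contains $u_m$ for all large $m$.
\item The manifold $M_m:=S^3_{u_m}$ is a homology sphere.
\item In the $2$-adic topology, $z_1(M_m)$ tends to $\theta/2$, and $z_n(M_m)$ tends to $0$ for all $n\geq2$.
\end{enumerate}
\end{propo}

\begin{proof}
Let $\Delta$ be a disk with four holes. Its mapping class group is the group of framed pure braids on four strands. For $i<j$, let $\beta_{ij}$ be the standard pure braid generator, with zero framings. Let $\beta_{ii}$ be the trivial braid with framing $1$ on the $i$-th strand and $0$ on the others. For $x\in\operatorname{Sym}_4(\Z)$, we set
\[ \beta(x):=\prod_{i\leq j}\beta_{ij}^{\,x_{ij}}, \]
the product being taken in a fixed order. The closure $L_x$ of $\beta(x)$ has linking matrix $x$. Surgery along $L_x$ gives the open book with page $\Delta$ and monodromy $\beta(x)$.

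Let $\mathbf 1$ be the identity matrix. For $x=-\mathbf 1$, the link $L_x$ is the unlink with framings $-1$, and the open book is $S^3$. The union of two of its pages is a Heegaard surface of genus $4$. We obtain $\Sigma$ by removing a disk from the second page, and the inclusion of the first page gives a homomorphism from the mapping class group of $\Delta$ to $\M$. Let $u(x)\in\M$ be the image of $\beta(x)\beta(-\mathbf1)^{-1}$. Twisting along a page composes the monodromy with the twisting map, so $S^3_{u(x)}$ is the result of surgery along $L_x$.

We now choose the matrices. Write $m!-1$ as a sum of four squares, that is, as the norm of a quaternion with integer coordinates. The matrix $T_0$ of left multiplication by this quaternion satisfies ${}^tT_0T_0=(m!-1)\mathbf1$ and $\det T_0=(m!-1)^2$. So its reduction modulo $m!$ has determinant $1$, and lifts to some $T\in\operatorname{SL}_4(\Z)$. The matrix $x_m:={}^tTT$ is positive definite, has determinant $1$, and satisfies
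\[ x_m\equiv-\mathbf1\pmod{m!}. \]
We set $u_m:=u(x_m)$. In a finite quotient of order at most $m$, the braids $\beta(x_m)$ and $\beta(-\mathbf1)$ have the same image. This proves (1), and (2) holds because $\det x_m=1$.

It remains to prove (3). With a fixed parenthesization, the Kontsevich integral of $\beta(x)$ is $\prod_{i\leq j}Z(\beta_{ij})^{x_{ij}}$, where each $Z(\beta_{ij})$ has constant term $1$. In each degree, it is therefore a polynomial in $x$ with rational coefficients. The series $\check Z(L_x)$ is obtained from it by multiplying by a series independent of $x$ and closing the strands. So the series $R$ associated with $L_x$ is also polynomial in $x$ in each degree. As $R$ has no strut, each degree of \eqref{eqaarhus} involves only finitely many degrees of $R$. Moreover, when $\det x=1$, the entries of $x^{-1}$ are polynomials in $x$. Thus, on the matrices of determinant $1$, each homogeneous part of $Z_0(L_x)$ is a polynomial function of $x$ with rational coefficients. Since $x_m$ tends to $-\mathbf1$ in the $2$-adic topology, $Z_0(L_{x_m})$ tends to $Z_0(L_{-\mathbf1})=Z_-^4$ in each degree. By \eqref{eqLMO} and \eqref{eqanomaly},
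\[ \LMO(M_m)=Z_+^{-4}\,Z_0(L_{x_m})\ \longrightarrow\ (Z_-/Z_+)^4=\exp(\theta/2). \]
Taking logarithms gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
Let $n\geq2$ and $k:=2n+1$. Let $\ell$ be a linear form on $\A_n\otimes\Q$, and set $\xi:=\ell(z_n(P_k))$. By Proposition \ref{propxi}, the additive invariant $F:=\ell\circ z_n-\xi\lambda$ is preserved by $J_k$-equivalence. It has degree $<k$ and factors through the finitely generated group $\HS/Y_k$, so a non-zero multiple of $F$ takes integer values. By Proposition \ref{propcont} and the first two assertions of Proposition \ref{propseq}, $F(M_m)$ tends to $0$ in the $2$-adic topology. By the third assertion, $z_n(M_m)$ tends to $0$ and $\lambda(M_m)$ tends to $\pm1$. Hence $\xi=0$, and $\ell\circ z_n$ is preserved by $J_k$-equivalence.
\end{proof}

\section{Classification of the $J_k$-equivalence}\label{sec4}

We now combine Theorems \ref{thA} and \ref{thB} with the description of the $Y$-filtration. This extends the strategy used for $k=3$ in \cite{MM} and for $k=4$ in \cite{Fae}.

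\begin{proof}[Proof of Theorem \ref{thC}]
The $J_k$-equivalence is compatible with connected sums and is implied by the $Y_k$-equivalence. So $\HS/J_k$ is a quotient of the finitely generated abelian group $G:=\HS/Y_k$. Set
\[ z:=(z_n)_{2\leq n<k/2}:G\longrightarrow V:=\bigoplus_{2\leq n<k/2}\A_n\otimes\Q . \]
By Theorem \ref{thGHL}, the map $(\lambda,z)$ induces an isomorphism $G\otimes\Q\simeq\Q\oplus V$. Let $G_0\subset G$ be the kernel of $\lambda$. Then $z(G_0)$ spans $V$, and the kernel of $z$ on $G_0$ is the torsion subgroup $G_{\mathrm{tor}}$ of $G$.

Since $\lambda(P_k)=1$, we have $G=\langle P_k\rangle\oplus G_0$. As $P_k$ is $J_k$-equivalent to $S^3$, the projection $G_0\to\HS/J_k$ is surjective. By Theorem \ref{thB}, the map $z$ factors through $\HS/J_k$. It follows that the kernel of
\[ z:\HS/J_k\longrightarrow V \]
is the image of the finite group $G_{\mathrm{tor}}$. This kernel is therefore the torsion subgroup of $\HS/J_k$, which proves (1) and the formula for the rank.

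If $G_{\mathrm{tor}}=0$, then $z$ is injective on $\HS/J_k$ and $(\lambda,z)$ is injective on $G$. This gives both assertions of (2). Finally, let $k\leq14$. By Proposition \ref{propfree}, the group $\A_n$ is torsion-free for all $n<k/2$. By Theorem \ref{thGHL}, the surgery map is then an isomorphism $\A_n\simeq Y_{2n}\HS/Y_{2n+1}$ for $2\leq n<k/2$, and $G$ is torsion-free.
\end{proof}

With the ranks recalled in Appendix \ref{appA}, we obtain the following table.
\[
\begin{array}{c|cccccc}
k&\leq4&5,6&7,8&9,10&11,12&13,14\\ \hline
\HS/J_k&0&\Z&\Z^2&\Z^4&\Z^6&\Z^9
\end{array}
\]

Although a finite ambiguity may remain for large $k$, the rational finite-type invariants of the $J_k$-equivalence are determined for all $k$.

\begin{coroll}
A rational finite-type invariant of homology 3-spheres is preserved by $J_k$-equivalence if and only if it is a polynomial in the coordinates of the $z_n$ with $2\leq n<k/2$.
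\end{coroll}

\begin{proof}
The condition is sufficient by Theorem \ref{thB}. Conversely, by the universality of the LMO invariant \cite{Le}, such an invariant is a polynomial $Q$ in $(\lambda,z_2,\dots,z_r)$ for some $r$. The values of $(\lambda,z_2,\dots,z_r)$ form a lattice of full rank. Let $E$ be the subspace defined by $z_n=0$ for $2\leq n<k/2$. By Theorem \ref{thC}, each lattice point of $E$ has a positive multiple which is realized by a homology sphere $J_k$-equivalent to $S^3$. So $Q$ is invariant under translation by these multiples, hence under translation by $E$.
\end{proof}

We end by translating our results in terms of the Ohtsuki series $\mathcal O(M)=1+6\lambda(M)(q-1)+\lambda_2(M)(q-1)^2+\cdots$.

\begin{coroll}
For all $n\geq1$, the series $q^{-6\lambda(M)}\mathcal O(M)$ modulo $(q-1)^{n+1}$ is preserved by $J_{2n+1}$-equivalence. For $n=2$ and $n=3$, it classifies both the $J_{2n+1}$-equivalence and the $J_{2n+2}$-equivalence. In particular, the $J_5$-equivalence and the $J_6$-equivalence are classified by $\lambda_2-18\lambda^2+3\lambda$.
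\end{coroll}

\begin{proof}
Let $W$ be the $\mathfrak{sl}_2$ weight system, and set $q=e^h$. By \cite{Oht00}, we have
\[ \log\big(q^{-6\lambda(M)}\mathcal O(M)\big)=\sum_{j\geq2}W(z_j(M))\,h^j . \]
The spaces $\A_2\otimes\Q$ and $\A_3\otimes\Q$ are lines on which $W$ does not vanish (see Appendix \ref{appA}). The coefficient of $h^2$ on the left is $\lambda_2-18\lambda^2+3\lambda$. It remains to apply Theorems \ref{thB} and \ref{thC}.
\end{proof}

\appendix
\section{Trivalent diagrams over the integers}\label{appA}

The ranks of $\A_1,\dots,\A_6$ are known to be $1,1,1,2,2,3$ (see \cite[Section 11]{Oht02}). Here we check that there is no torsion in this range. The operator $t$ and the relation \eqref{eqprism} below are familiar over $\Q$ from the work of Vogel \cite{Vog}. Our only concern is to avoid denominators.

\begin{propo}\label{propfree}
The group $\A_n$ is free abelian for $n\leq6$.
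\end{propo}

\begin{proof}
It is enough to generate $\A_1,\dots,\A_6$ by $1,1,1,2,2,3$ elements respectively. We use the IHX relation in the following two forms, both valid over $\Z$.
\begin{itemize}
\item[(a)] An edge attached near a vertex can be slid across this vertex. Up to signs, the result is the sum of the two graphs where it is attached to one of the other two half-edges.
\item[(b)] Exchanging two consecutive edges attached to a cycle changes the graph by a graph in which this cycle is shorter by one.
\end{itemize}
By applying (a) at all the vertices on one side of a bridge, we see that a closed graph with a bridge is zero. In particular, so is a graph with a looped edge, and $\A_1$ is generated by $\theta$. Let $C_r\subset\A_n$ be the subgroup generated by the graphs having a cycle of length at most $r$. A trivalent graph with no cycle of length at most $5$ has at least $14$ vertices, so $\A_n=C_5$ for $n\leq6$. We denote by $\Pi_r$ the prism over an $r$-gon, with the vertex orientations given by a planar embedding.

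\medskip
\noindent\emph{Step 1: triangles.} For $n\geq2$, the IHX relation on an edge adjacent to a double edge gives two graphs with a triangle. So $C_3$ is generated by the graphs obtained by blowing up a vertex into a triangle. In particular $\A_2=C_3$ is generated by the tetrahedron.

The result of a blow-up does not depend on the vertex. Indeed, let $\square(a,b,c,e)$ be a square with four legs in this cyclic order. By (b), the two blow-ups of the graph made of two adjacent vertices, with legs $a,b$ and $c,e$, are
\[ \square(a,b,c,e)-\square(b,a,c,e)\qquad\text{and}\qquad\square(a,b,c,e)-\square(a,b,e,c). \]
They are equal, because a reflection of the square reverses four vertices and so $\square(b,a,c,e)=\square(a,b,e,c)$. An AS or IHX relation involves at most two vertices. Hence, for $n\geq3$, the blow-up defines a homomorphism $t:\A_{n-1}\to\A_n$, whose image is $C_3$.

\medskip
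\noindent\emph{Step 2: removing a cycle.} Let $r\in\{4,5\}$ and $n\leq6$. Consider a graph $X$ with $r$ legs and $2n-r$ trivalent vertices, each component of which has a leg. Attaching the legs to a circle gives an element $[X]\in C_r/C_{r-1}$. By (b), it does not depend on the order of the legs. These elements generate $C_r/C_{r-1}$.

We have $[X]=0$ if $X$ has a cycle of length less than $r$, a strut, or two legs with a common vertex. We also have $[X]=0$ if a component of $X$ has a single leg, because this leg is a bridge. Suppose that none of this happens. Then no component is a tree, so each component has at least $r$ trivalent vertices. Thus $X$ is connected, except perhaps if $r=4$, $n=6$, and there are two components with four trivalent vertices and two legs each. But such a component contains a cycle of length at most $3$.

So we may assume that $X$ is connected. Its first Betti number is then $b=n-r+1$, and $1\leq b\leq3$. It is obtained by attaching $r$ legs to the edges of a \emph{core}, which is a circle if $b=1$ and a trivalent graph otherwise. By (a), the legs can be moved off any spanning tree of the core. We can therefore apply the IHX relation to any edge of the core which is not a loop. Applied to a bridge with an endpoint on a cycle, it lowers the number of bridges. For $b=2$, the only core without a bridge is $\theta$. For $b=3$, there are two: the tetrahedron, and the necklace with two double edges. The IHX relation on a simple edge of the necklace gives two tetrahedra. We are left with the following generators.
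\begin{itemize}
\item If $b=1$, then $X$ is a wheel and $[X]=\pm\Pi_r$.
\item If $b=2$, the core is $\theta$, with $i$ and $j$ legs on two of its edges and $i+j=r$. We denote this graph by $x^iy^j$. It has cycles of lengths $i+2$ and $j+2$.
\item If $b=3$, the core is a tetrahedron, with $i$, $j$ and $l$ legs on the three edges of one face and $i+j+l=r=4$. This graph has cycles of lengths $i+3$, $j+3$ and $l+3$.
\end{itemize}

\noindent\emph{Step 3: counting generators.} For $r=5$, all the above generators contain a cycle of length at most $4$. Hence $\A_n=C_4$ for $n\leq6$. For $r=4$, we obtain that $\A_n/t\A_{n-1}$ is trivial if $n=3$ and cyclic if $n=4,5,6$. A generator is $\Pi_4$ for $n=4$, it is $[x^2y^2]=\pm\Pi_5$ for $n=5$, and it is the graph with $(i,j,l)=(2,1,1)$ for $n=6$. So $\A_3$ is generated by $\Pi_3$, the group $\A_4$ by $t\Pi_3$ and $\Pi_4$, and $\A_5$ by $t^2\Pi_3$, $t\Pi_4$ and $\Pi_5$. It remains to eliminate one of these last three generators, for then $\A_6$ is generated by three elements.

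Consider the core $\theta$ with one leg on its first edge and three legs on its third edge. This graph contains a triangle. By (a), it is equal to $\pm x(x+y)^3$. All the monomials of this expression except $3x^2y^2$ contain a cycle of length at most $3$. Hence $3\Pi_5\in C_3$, that is,
\[ 3\,\Pi_5=\alpha\,t^2\Pi_3+\beta\,t\Pi_4\qquad\text{for some }\alpha,\beta\in\Z . \]
To find $\alpha$ and $\beta$, we use the two weight systems of \cite{BN}. On a planar graph, the $\mathfrak{sl}_2$ weight system counts the $3$-colorings of the edges, up to a non-zero factor depending only on $n$. These numbers are $6$, $24$ and $30$ for $\Pi_3$, $\Pi_4$ and $\Pi_5$, and they are unchanged by $t$. The leading coefficient of the $\mathfrak{sl}_N$ weight system is a signed count of the embeddings in the sphere, and equals $2$ on a $3$-connected planar graph. We get $90=6\alpha+24\beta$ and $6=2\alpha+2\beta$, so $\alpha=-1$ and $\beta=4$. Thus
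\begin{equation}\label{eqprism}
t^2\Pi_3=4\,t\Pi_4-3\,\Pi_5
\end{equation}
holds in $\A_5$, which is therefore generated by two elements.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BN} D.~Bar-Natan. Lie algebras and the four color theorem. \emph{Combinatorica}, 17:43--52, 1997.

\bibitem{BGRT} D.~Bar-Natan, S.~Garoufalidis, L.~Rozansky and D.~P. Thurston. The \AA rhus integral of rational homology 3-spheres I, II, III. \emph{Selecta Math.}, 8:315--371, 2002, and 10:305--324, 2004.

\bibitem{BL} D.~Bar-Natan and R.~Lawrence. A rational surgery formula for the LMO invariant. \emph{Israel J. Math.}, 140:29--60, 2004.

\bibitem{BLS} H.~Bass, M.~Lazard and J.-P. Serre. Sous-groupes d'indice fini dans $SL(n,\Z)$. \emph{Bull. Amer. Math. Soc.}, 70:385--392, 1964.

\bibitem{Bir} J.~S. Birman. On the equivalence of Heegaard splittings of closed, orientable 3-manifolds. In \emph{Knots, groups, and 3-manifolds}, Ann. of Math. Studies 84, pages 137--164, 1975.

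\bibitem{BC} J.~S. Birman and R.~Craggs. The $\mu$-invariant of 3-manifolds and certain structural properties of the group of homeomorphisms of a closed, oriented 2-manifold. \emph{Trans. Amer. Math. Soc.}, 237:283--309, 1978.

\bibitem{Del} P.~Deligne. Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques. \emph{C. R. Acad. Sci. Paris S\'er. A-B}, 287:A203--A208, 1978.

\bibitem{Fae} Q.~Faes. Triviality of the $J_4$-equivalence among homology 3-spheres. arXiv:2105.14253, 2021.

\bibitem{FNW} M.~Felder, F.~Naef and T.~Willwacher. Stable cohomology of graph complexes. \emph{Selecta Math.}, 29, 2023.

\bibitem{GGP} S.~Garoufalidis, M.~Goussarov and M.~Polyak. Calculus of clovers and finite type invariants of 3-manifolds. \emph{Geom. Topol.}, 5:75--108, 2001.

\bibitem{Gou} M.~Goussarov. Finite type invariants and $n$-equivalence of 3-manifolds. \emph{C. R. Acad. Sci. Paris S\'er. I Math.}, 329:517--522, 1999.

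\bibitem{Hab} K.~Habiro. Claspers and finite type invariants of links. \emph{Geom. Topol.}, 4:1--83, 2000.

\bibitem{HM} K.~Habiro and G.~Massuyeau. From mapping class groups to monoids of homology cobordisms: a survey. In \emph{Handbook of Teichm\"uller theory, Volume III}, pages 465--529. Eur. Math. Soc., 2012.

\bibitem{Hai97} R.~Hain. Infinitesimal presentations of the Torelli groups. \emph{J. Amer. Math. Soc.}, 10:597--651, 1997.

\bibitem{Joh} D.~Johnson. The structure of the Torelli group III. The abelianization of $\mathcal I$. \emph{Topology}, 24:127--144, 1985.

\bibitem{KRW} A.~Kupers and O.~Randal-Williams. On the Torelli Lie algebra. \emph{Forum Math. Pi}, 11:e13, 2023.

\bibitem{Le} T.~T.~Q. Le. An invariant of integral homology 3-spheres which is universal for all finite type invariants. In \emph{Solitons, geometry, and topology: on the crossroad}, pages 75--100. Amer. Math. Soc., 1997.

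\bibitem{LMO} T.~T.~Q. Le, J.~Murakami and T.~Ohtsuki. On a universal perturbative invariant of 3-manifolds. \emph{Topology}, 37:539--574, 1998.

\bibitem{MM} G.~Massuyeau and J.-B. Meilhan. Equivalence relations for homology cylinders and the core of the Casson invariant. \emph{Trans. Amer. Math. Soc.}, 365:5431--5502, 2013.

\bibitem{Mey} W.~Meyer. Die Signatur von Fl\"achenb\"undeln. \emph{Math. Ann.}, 201:239--264, 1973.

\bibitem{Mor89} S.~Morita. Casson's invariant for homology 3-spheres and characteristic classes of surface bundles I. \emph{Topology}, 28:305--323, 1989.

\bibitem{Mor91} S.~Morita. On the structure of the Torelli group and the Casson invariant. \emph{Topology}, 30:603--621, 1991.

\bibitem{MSS} S.~Morita, T.~Sakasai and M.~Suzuki. Torelli group, Johnson kernel, and invariants of homology spheres. \emph{Quantum Topol.}, 11:379--410, 2020.

\bibitem{NW} F.~Naef and T.~Willwacher. The Johnson homomorphism, embedding calculus and graph complexes. Preprint, arXiv:2602.09915, 2026.

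\bibitem{Now} P.~W. Nowak. Property $(T)$ and nonlinearity of mapping class group quotients. Preprint, arXiv:2609.12196, 2026.

\bibitem{Oht00} T.~Ohtsuki. The perturbative $SO(3)$ invariant of rational homology 3-spheres recovers from the LMO invariant. \emph{Topology}, 39:1103--1135, 2000.

\bibitem{Oht02} T.~Ohtsuki (editor). Problems on invariants of knots and 3-manifolds. \emph{Geom. Topol. Monogr.}, 4:377--572, 2002.

\bibitem{Pit} W.~Pitsch. Integral homology 3-spheres and the Johnson filtration. \emph{Trans. Amer. Math. Soc.}, 360:2825--2847, 2008.

\bibitem{PR} W.~Pitsch and R.~Riba. Finite type invariants in low degrees and the Johnson filtration. arXiv:2311.09924, 2023.

\bibitem{Seg} D.~Segal. \emph{Polycyclic groups}. Cambridge Tracts in Mathematics 82. Cambridge University Press, 1983.

\bibitem{Tur} V.~G. Turaev. First symplectic Chern class and Maslov indices. \emph{J. Soviet Math.}, 37:1115--1127, 1987.

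\bibitem{Vog} P.~Vogel. Algebraic structures on modules of diagrams. \emph{J. Pure Appl. Algebra}, 215:1292--1339, 2011.

\end{thebibliography}
\end{document}
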